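\documentclass[review]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\loc}{\textnormal{loc}}
\newcommand{\uu}{\mathfrak{u}(k)}
\newcommand{\An}{\mathcal{A}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{frontmatter}

\title{Continuity and blow-up rate of the two-dimensional harmonic map flow into symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
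Topping showed that the harmonic map flow from a surface can become discontinuous at a finite singular time, and conjectured that this never happens for real-analytic targets. We prove the conjecture for all closed locally symmetric targets, in particular for round spheres, with no restriction on the data. The map at the singular time $T$ is H\"older continuous with every exponent less than one, and all the lost energy concentrates within distance $(T-t)^{\beta}$ of the singular set, for every $\beta<1$. The threshold $\beta=1$ is optimal. The proof adapts the scheme used for Yamabe flows by Brendle and by Chan, Sire and Sun, which rests on a {\L}ojasiewicz inequality that survives bubbling. We obtain such an inequality from a Chern--Simons formula for the energy.
\end{abstract}

\end{frontmatter}

\tableofcontents

\section{Introduction}

The problem of finding a harmonic map in a given homotopy class led Eells and Sampson \cite{ES} to the gradient flow of the Dirichlet energy $E(u)=\frac12\int|\nabla u|^2$, namely
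\begin{equation}\label{eq:flow}
\p_tu=\tau(u),\qquad u:\Sigma\times[0,T)\to N.
\end{equation}
Here $N$ is a closed Riemannian manifold and $\tau$ is the tension field. When $\Sigma$ is a surface, Struwe \cite{Struwe85} proved that a solution of bounded energy converges smoothly, as $t\uparrow T<\infty$, away from a finite set $S$. The limit $u(T)$ is called the \emph{body map}, and
\begin{equation}\label{eq:atoms}
\tfrac12|\nabla u(t)|^2\,d\mu\rightharpoonup\tfrac12|\nabla u(T)|^2\,d\mu+\sum_{x_0\in S}e(x_0)\,\delta_{x_0},\qquad e(x_0)>0.
\end{equation}
Chang, Ding and Ye \cite{CDY} showed that $S$ can be nonempty for $N=\Sp^2$. The lost energy $e(x_0)$ is carried by finitely many harmonic spheres, called bubbles; see \cite{Qing95,DT,QT,JLS}.

These results do not describe $u(T)$ near $S$, and a map of finite energy need not be continuous. The question of continuity was raised, for instance, in \cite{Qing03}. Topping \cite{ToppingWinding} constructed a smooth target and a flow whose body map is discontinuous. He also showed that the general bound $o(\sqrt{T-t})$ for the size of the bubbles cannot be improved by a power of $T-t$. His target is not analytic, and he proposed the following (see also \cite{WaldronStrict}).

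\begin{conj}[Topping]\label{conj}
If $N$ is real-analytic, then $u(T)$ extends continuously across $S$.
\end{conj}

Song and Waldron \cite{SW} proved continuity for almost holomorphic initial maps into K\"ahler manifolds of nonnegative holomorphic bisectional curvature. Waldron \cite{WaldronStrict} proved H\"older continuity under the hypothesis that the blow-up is \emph{strictly of type II}, which means that the energy concentrates at a scale $O((T-t)^{\beta})$ for some $\beta>\frac12$. Much more is known for equivariant maps into $\Sp^2$; see \cite{AHM,RS,Kim}. For general data we know of no proof of continuity, or of the strict type II property, even for the round $\Sp^2$.

We prove both statements when $N$ is locally symmetric. This class contains the round spheres, the projective spaces, the Grassmannians and the compact Lie groups with bi-invariant metrics.

\begin{thm}\label{main}
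Let $\Sigma$ be a Riemannian surface without boundary, not necessarily complete, and let $N$ be a closed locally symmetric space. Let $u$ be a smooth solution of \eqref{eq:flow} with $T<\infty$ and $\sup_{t<T}E(u(t))<\infty$. Then $u(T)$ extends to a map in $C^{\gamma}_{\loc}(\Sigma;N)$ for every $\gamma<1$.

Moreover, let $x_0\in S$ and $\beta\in(\frac12,1)$, and write $r=\dist(x,x_0)$.
\begin{enumerate}
\item[(i)] There is a constant $C$ such that
\[
\dist\big(u(x,t),u(x_0,T)\big)+r\,|\nabla u(x,t)|\leq C\,\frac{(r^2+T-t)^{\beta}}{r}
\]
for all $(x,t)$ sufficiently close to $(x_0,T)$ with $t\le T$, $x\neq x_0$ and $r\geq(T-t)^\beta$.
\item[(ii)] We have
\[
\lim_{t\uparrow T}E\big(u(t);B_{(T-t)^\beta}(x_0)\big)=e(x_0).
\]
Consequently $(T-t)^{\beta}\sup_{V}|\nabla u(t)|\to\infty$ for every neighborhood $V$ of $x_0$.
\end{enumerate}
\end{thm}

\begin{remark}
Statement (ii) is false for every $\beta>1$. Indeed, the solutions into $\Sp^2$ constructed by Rapha\"el and Schweyer \cite{RS} and by D\'avila, del Pino and Wei \cite{DPW} have bubbles of size comparable to $(T-t)/|\log(T-t)|^2$, as predicted in \cite{BHK}. Thus, up to a factor $(T-t)^{o(1)}$, no singularity forms more slowly than these.
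\end{remark}

\begin{remark}
The symmetry of the target is essential to our argument. We do not prove Conjecture \ref{conj} for general analytic targets, and we do not treat the endpoints $\beta=1$ and $\gamma=1$.
\end{remark}

Our strategy comes from the work of Chan, Sire and Sun \cite{CSS} on the fractional Yamabe flow, which builds on that of Brendle \cite{Brendle}. Their central estimate bounds the gap between the energy and its limit, from above only, by a superlinear power of the gradient. Unlike Simon's inequality \cite{Simon}, it holds along sequences that bubble. It is proved by treating the compact and the noncompact behavior separately, and it uses that the leading correction to the energy of a bubble has a favorable sign. We prove an estimate of this kind, Proposition \ref{prop:key}, for the Gaussian energy of \cite{Struwe88} in self-similar variables. In \cite{CSS} the favorable sign comes from positive mass. Here it comes from the maximum of the Gaussian at the origin.

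The bubbles have to be handled differently, since harmonic spheres form large families and may be nested. For maps between two-spheres, {\L}ojasiewicz inequalities with bubbling are due to Topping \cite{ToppingRepulsion} and Waldron \cite{WaldronLoj}; see \cite{MRS} for simple bubble trees on other surfaces. The inequality of \cite{WaldronLoj} has exponent one in general, and a larger exponent unless the map is nearly constant on an open set. At a finite-time singularity the rescaled maps fall exactly into this exceptional case.

We avoid any bubble decomposition. A harmonic map into the unitary group carries a loop of flat connections \cite{Pohlmeyer,Uhlenbeck89}, and the energy of a harmonic sphere is $8\pi$ times an integer \cite{Valli}, which is a degree in the loop group \cite{Segal}. For an arbitrary map, the curvature of the same loop is proportional to the tension field, and its Chern--Simons invariant is proportional to the energy. Computing this invariant in Coulomb gauge gives a formula for the energy modulo $8\pi$, and hence the estimate in Proposition \ref{prop:quant}.

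\section{Preliminaries and basic identities}

We first state the classical facts that we use. They go back to \cite{Struwe85}; see also \cite{LW}. Their proofs are local in $\Sigma$.

\begin{prop}\label{prop:struwe}
Let $N$ be closed and let $u$ be a smooth solution of \eqref{eq:flow} with $T<\infty$ and bounded energy. Let $K\subset\Sigma$ be compact.
\begin{enumerate}
\item We have $\p_tu\in L^2(K\times[0,T))$. There is a finite set $S$ such that $u$ extends smoothly to $(\Sigma\setminus S)\times[0,T]$ and \eqref{eq:atoms} holds.
\item There are $\eps_*,r_*,C>0$ such that, if $x\in K$, $r\le r_*$, $r^2\leq t<T$ and
\[
\eta:=\sup_{t-r^2\leq t'\leq t}E(u(t');B_r(x))\leq\eps_*,
\]
then $r|\nabla u(x,t)|+r^2|\p_tu(x,t)|\leq C\sqrt{\eta}$.
\end{enumerate}
\end{prop}

We give the unitary group $U(k)$ the bi-invariant metric defined by $\ip{X,Y}=-\tr(XY)$ on its Lie algebra $\uu$. The next lemma reduces the problem to this target. The facts about symmetric spaces used in its proof can be found in \cite{Helgason}.

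\begin{lem}\label{lem:cartan}
Under the assumptions of Theorem \ref{main}, every $x_0\in\Sigma$ lies in a disc $D$ for which there is a smooth solution $\hat u:D\times[T/2,T)\to U(k)$ of \eqref{eq:flow} with
\[
|\nabla\hat u|\leq C|\nabla u|,\qquad|\nabla u|\leq C|\nabla\hat u|+C.
\]
\end{lem}

\begin{proof}
The universal cover of $N$ is a product $N_1\times N_2$, where $N_1$ is a compact symmetric space and $N_2$ has nonpositive curvature. Over a disc, $u$ lifts to a pair $(u_1,u_2)$ of solutions of \eqref{eq:flow}. Bochner's formula gives $(\p_t-\Delta)|\nabla u_2|^2\leq C|\nabla u_2|^2$. By the mean value inequality and the energy bound, $\nabla u_2$ is bounded on a smaller disc for $t\geq T/2$.

Let $s_p$ be the geodesic symmetry of $N_1$ at $p$, and let $\varpi$ be a faithful unitary representation of the compact group of isometries of $N_1$. Consider the Cartan map $\iota(p)=\varpi(s_p)\in U(k)$. If $c$ is a nonconstant geodesic, then $t\mapsto s_{c(t)}s_{c(0)}$ is a one-parameter group which moves $c(0)$ to $c(2t)$. Hence $\iota\circ c$ is a nonconstant geodesic of $U(k)$. So $\iota$ is an immersion with $\nabla d\iota=0$, and $\tau(\iota\circ u_1)=d\iota(\tau(u_1))$. We take $\hat u=\iota\circ u_1$.
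\end{proof}

For a smooth map $w$ from a planar domain to $U(k)$ we write
\[
\alpha=w^{-1}dw=\alpha_1\,dy^1+\alpha_2\,dy^2,\qquad f=w^{-1}\tau(w).
\]
Then $|\alpha|=|\nabla w|$, and
\begin{equation}\label{eq:divcurl}
\p_1\alpha_1+\p_2\alpha_2=f,\qquad\p_1\alpha_2-\p_2\alpha_1=-[\alpha_1,\alpha_2].
\end{equation}
We use the contractions $y\cdot\alpha=y^1\alpha_1+y^2\alpha_2$ and $y^\perp\cdot\alpha=y^1\alpha_2-y^2\alpha_1$. Let $G=e^{-|y|^2/4}$, and let $\|\cdot\|_G$ be the norm of $L^2_G=L^2(\R^2,G\,dy)$.

We call $w:\R^2\to U(k)$ \emph{admissible} if it is smooth with bounded first and second derivatives. For such a map we define the Gaussian energy, its negative gradient and the size of that gradient by
\[
\Theta(w)=\tfrac12\|\alpha\|_G^2,\qquad q=G^{-1}\Div(G\alpha)=f-\tfrac12\,y\cdot\alpha,\qquad\eps(w)=\|q\|_G.
\]
The following Pohozaev computation is the usual reason why there are no self-similar singularities in two dimensions.

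\begin{lem}\label{lem:poho}
For admissible $w$ we have
\begin{equation}\label{eq:poho}
\big\||y|\alpha\big\|_G\leq4\eps(w),\qquad\|f\|_G^2+\tfrac14\|y^\perp\cdot\alpha\|_G^2=\eps(w)^2.
\end{equation}
\end{lem}

\begin{proof}
Since $\ip{\alpha_i,[\alpha_i,\alpha_j]}=0$, \eqref{eq:divcurl} gives $\sum_i\ip{\alpha_i,\p_i\alpha_j}=\frac12\p_j|\alpha|^2$. Integrating by parts twice,
\[
\int\ip{q,y\cdot\alpha}G=-\int\Big(|\alpha|^2+\tfrac12\,y\cdot\nabla|\alpha|^2\Big)G=-\frac14\int|y|^2|\alpha|^2G.
\]
The first claim follows from the Cauchy--Schwarz inequality. For the second, expand the square of $f=q+\frac12y\cdot\alpha$ and use $|y|^2|\alpha|^2=|y\cdot\alpha|^2+|y^\perp\cdot\alpha|^2$.
\end{proof}

\section{Decay of the rescaled flow and continuity}

Theorem \ref{main} rests on the following inequality, which is proved in Sections \ref{sec:compact} and \ref{sec:noncompact}.

\begin{prop}\label{prop:key}
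Given $k$, $\Theta_0$ and $\sigma>0$, there are $\eps_0,C>0$ with the following property. If $w$ is admissible, $\Theta(w)\leq\Theta_0$ and $\eps(w)\leq\eps_0$, then for some $n\in\Z$,
\[
-C\eps(w)^2\leq\Theta(w)-8\pi n\leq(1+\sigma)\,\eps(w)^2.
\]
\end{prop}

The exponent $2$ will give H\"older continuity, and the constant $1+\sigma$ will give the full range $\beta<1$.

In the next two lemmas, $u$ is a solution of bounded energy with values in $U(k)$. We use isothermal coordinates centered at a given point $x_0$, in which
\[
\p_tu=\omega\,\tau_0(u),\qquad\omega(0)=1.
\]
Here $\omega$ is smooth and $\tau_0$ is the Euclidean tension field. Balls, gradients and integrals are Euclidean from now on; the energy is unaffected. Fix $r_0>0$ such that $\overline{B}_{3r_0}\setminus\{0\}$ contains no singular point and $\frac12\leq\omega\leq\frac32$ on $B_{3r_0}$.

Let $\Psi:\R^2\to\overline B_{2r_0}$ be a smooth map with bounded derivatives which is the identity on $B_{r_0}$ and sends $\R^2\setminus B_{r_0}$ into $\{r_0\leq|x|\leq2r_0\}$. Put $\tilde u(x,t)=u(\Psi(x),t)$ and, for large $s$,
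\[
w(y,s)=\tilde u(e^{-s/2}y,\,T-e^{-s}).
\]
Each $w(\cdot,s)$ is admissible. We write $\Theta(s)$ and $\eps(s)$ for the associated quantities.

\begin{lem}\label{lem:decay}
For every $\kappa\in(0,1)$ there is a constant $C$ such that, for large $s$,
\[
\int_s^\infty\eps(s')^2\,ds'\leq Ce^{-\kappa s}.
\]
\end{lem}

\begin{proof}
The error $\p_t\tilde u-\tau_0(\tilde u)$ is bounded by $C|x||\p_tu|$ in $B_{r_0}$ and by $C$ elsewhere. Since $|y|^2G$ is bounded, it follows that $w^{-1}\p_sw=q+\mathcal R$ with
\[
\|\mathcal R\|_G^2\leq e^{-s}g(s),\qquad g(s)=Ce^{-s}\Big(1+\int_{B_{r_0}}|\p_tu(x,T-e^{-s})|^2dx\Big).
\]
The function $g$ is integrable, by Proposition \ref{prop:struwe}(1). Choose $\sigma\in(0,1)$ with $\kappa=\frac{1-\sigma}{1+\sigma}$. Then
\begin{equation}\label{eq:Thetaprime}
\Theta'=-\int\ip{q,q+\mathcal R}G\leq-(1-\sigma)\eps^2+C e^{-s}g.
\end{equation}
As $\Theta\geq0$, we see that $\Theta$ is bounded, that it has a limit, and that $\eps^2$ is integrable. Applying Proposition \ref{prop:key} along a sequence of times with $\eps\to0$, we find that the limit is $8\pi n$ for some $n\in\Z$.

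We claim that $\Theta(s)-8\pi n\leq(1+\sigma)\eps(s)^2$ for all large $s$. Decrease $\eps_0$ so that $(C+2)\eps_0^2<1$ in Proposition \ref{prop:key}. If $\eps(s)\leq\eps_0$, the integer given by that proposition must be $n$, and the claim follows. Otherwise $\Theta(s)-8\pi n\leq\eps_0^2\leq\eps(s)^2$, because $s$ is large.

By \eqref{eq:Thetaprime} and the claim,
\[
\frac{d}{ds}\Big(e^{\kappa s}(\Theta-8\pi n)\Big)\leq Cg,
\]
so that $\Theta(s)-8\pi n\leq Ce^{-\kappa s}$. We conclude by integrating \eqref{eq:Thetaprime} from $s$ to $\infty$.
\end{proof}

Next we propagate this decay up to the singular time.

\begin{lem}\label{lem:moment}
For every $\kappa\in(0,1)$ there is a constant $C$ such that, for small $r$,
\begin{equation}\label{eq:moment}
\int_{B_r}|x|^2|\nabla u(x,t)|^2dx\leq Cr^{2+2\kappa}\qquad\text{for all }T-r^2\leq t<T.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:decay} there is $r_1=e^{-s_1/2}\in[r,2r]$ with $\eps(s_1)^2\leq Cr^{2\kappa}$. Let $P_0$ be smooth and nondecreasing, with $P_0(z)=z$ for $z\leq1$ and $P_0(z)=2$ for $z\geq4$. Let $\chi\in C_c^\infty(B_{r_0};[0,1])$ equal $1$ on $B_{r_0/2}$. For $T-r_1^2\leq t<T$ set
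\[
P=P_0\Big(\frac{|x|^2}{T-t}\Big),\qquad\Lambda=r_1^2+3(T-t),\qquad\Phi=e^{-|x|^2/\Lambda},
\]
and $I(t)=\frac12\int\chi P\Phi|\nabla u|^2dx$. Then
\[
I'=\frac12\int\chi\,\p_t(P\Phi)|\nabla u|^2-\int\chi P\Phi\,\omega^{-1}|\p_tu|^2-\int\ip{\p_tu,\nabla(\chi P\Phi)\cdot\nabla u}.
\]
The dissipation and the terms in which $\Phi$ is differentiated add up to at most
\[
\int\chi P\Phi\Big(-\frac{3|x|^2}{2\Lambda^2}|\nabla u|^2-\omega^{-1}|\p_tu|^2+\frac{2|x|}{\Lambda}|\p_tu||\nabla u|\Big).
\]
This is nonpositive, because $\omega\leq\frac32$. The term with $\nabla\chi$ is at most $Ce^{-c/r^2}$, because $u$ is smooth up to time $T$ on the support of $\nabla\chi$.

The derivatives of $P$ are supported in $\{|x|\leq2\sqrt{T-t}\}$, and satisfy $|\p_tP|\leq C|x|^2(T-t)^{-2}$ and $|\nabla P|\leq C|x|(T-t)^{-1}$. In self-similar variables their contribution is at most
\[
\frac{C}{T-t}\int_{B_2}\big(|y|^2|\alpha|^2+|f||y||\alpha|\big)dy\leq\frac{C\eps(s)^2}{T-t},
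\]
by \eqref{eq:poho}. At $t=T-r_1^2$ we have $\Phi=G(y)$ and $P\leq C|y|^2$, so $I\leq C\eps(s_1)^2$ there. Since $dt/(T-t)=ds$, we obtain
\[
I(t)\leq C\eps(s_1)^2+C\int_{s_1}^\infty\eps^2\,ds+Ce^{-c/r^2}\leq Cr^{2\kappa}.
\]
Finally, if $|x|\leq r$ and $T-t\leq r^2$, then $\Phi\geq e^{-1}$ and $P\geq|x|^2/r^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ now take values in $N$, and let $x_0\in S$. We apply Lemma \ref{lem:moment} to the map $\hat u$ of Lemma \ref{lem:cartan}. Since $\int_{B_r}|x|^2dx\leq Cr^4$, estimate \eqref{eq:moment} also holds for $u$.

Fix $\beta\in(\frac12,1)$ and choose $\kappa<1$ with $1+\kappa>2\beta$. Let $\ell=(|x|^2+T-t)^{1/2}$ be small, and suppose that $|x|\geq\frac12(T-t)^\beta$. The factor $\frac12$ covers the difference between $|x|$ and $\dist(x,x_0)$. We have $\ell^{2\beta}\leq3|x|$. By \eqref{eq:moment} with $r=2\ell$,
\[
\sup_{t-|x|^2/4\leq t'\leq t}E\big(u(t');B_{|x|/2}(x)\big)\leq\frac{C\ell^{2+2\kappa}}{|x|^2}\leq C\ell^{2(1+\kappa-2\beta)}.
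\]
The right-hand side is small, so Proposition \ref{prop:struwe}(2) yields
\begin{equation}\label{eq:pointwise}
|x||\nabla u(x,t)|+|x|^2|\p_tu(x,t)|\leq C\frac{\ell^{2\beta}}{|x|}.
\end{equation}

Letting $t\uparrow T$ gives $|\nabla u(x,T)|\leq C|x|^{2\beta-2}$. Integration along rays and circles shows that $u(T)$ extends to $x_0$ as a map of class $C^{2\beta-1}$. This proves the first assertion, as $\beta<1$ is arbitrary.

If $|x|^2\geq T-t$, we integrate the bound for $\p_tu$ from $t$ to $T$ and get
\[
\dist(u(x,t),u(x_0,T))\leq C|x|^{2\beta-1}.
\]
If $|x|^2<T-t$, we first integrate $\nabla u$ along the ray from $x$ to the circle of radius $\sqrt{T-t}$, which costs at most $C(T-t)^\beta/|x|$. Together with \eqref{eq:pointwise}, this proves (i).

For (ii), use \eqref{eq:pointwise} with an exponent $\beta'\in(\beta,1)$. For small $\rho$ and $t$ close to $T$,
\[
E\big(u(t);B_\rho\setminus B_{\frac12(T-t)^\beta}\big)\leq C\rho^{4\beta'-2}+C(T-t)^{2(\beta'-\beta)}.
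\]
Let $t\uparrow T$ and then $\rho\to0$, and use \eqref{eq:atoms}. This gives the limit in (ii). Since $e(x_0)>0$, it follows that $\sup_V|\nabla u(t)|\geq c(T-t)^{-\beta}$ for $t$ close to $T$. The same bound with $\beta'$ in place of $\beta$ gives the last assertion.
\end{proof}

It remains to prove Proposition \ref{prop:key}.

\section{The compact part}\label{sec:compact}

In this section $w_j$ is a sequence of admissible maps with $0<\eps_j:=\eps(w_j)\to0$. We normalize
\[
\hat\alpha_j=\eps_j^{-1}w_j^{-1}dw_j,\qquad\hat f_j=\Div\hat\alpha_j.
\]
By \eqref{eq:poho}, after passing to a subsequence there are finite measures $\mu_1,\mu_2$ with
\[
|\hat f_j|^2G\,dy\rightharpoonup\mu_1,\qquad|y|^2|\hat\alpha_j|^2G\,dy\rightharpoonup\mu_2.
\]
We record their atoms at the origin:
\begin{equation}\label{eq:defect}
\varphi=\mu_1(\{0\})^{1/2},\qquad m=\mu_2(\{0\})^{1/2}.
\end{equation}
Away from the origin the problem becomes linear, and the singularity of the limit is removable.

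\begin{lem}\label{lem:limit}
After passing to a further subsequence, there is $v\in H^2_{\loc}(\R^2;\uu)$ with $(1+|y|)\nabla v\in L^2_G$ and $\Delta v\in L^2_G$ such that
\begin{enumerate}
\item $\int_{|y|>\rho}|\hat\alpha_j-dv|^2G\to0$ for every $\rho>0$;
\item $\hat f_j\rightharpoonup\Delta v$ and $y^\perp\cdot\hat\alpha_j\rightharpoonup y^\perp\cdot\nabla v$ weakly in $L^2_G$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:poho} and Lemma \ref{lem:epsreg}, on each annulus $\{R^{-1}\leq|y|\leq R\}$ and for large $j$ we can write $w_j=w_j(1,0)\exp v_j$. Here $v_j/\eps_j$ is bounded in $H^2$, and $\hat\alpha_j-dv_j/\eps_j\to0$ in $L^2$. A diagonal argument gives $v\in H^2_{\loc}(\R^2\setminus\{0\})$ with $\hat\alpha_j\to dv$ in $L^2_{\loc}(\R^2\setminus\{0\})$.

The bound $\||y|\hat\alpha_j\|_G\leq4$ gives $|y|\nabla v\in L_G^2$ and the weak convergence of $y^\perp\cdot\hat\alpha_j$. It also gives $\int_{|y|>R}|\hat\alpha_j|^2G\leq16R^{-2}$, and (1) follows. We may assume that $\hat f_j\rightharpoonup f_\infty$ in $L^2_G$.

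Let $\zeta\in C_c^\infty(\R^2)$ be constant near the origin. The identity $\hat f_j=\Div\hat\alpha_j$ holds in the whole plane, so
\[
\int\nabla\zeta\cdot\nabla v=-\int\zeta f_\infty.
\]
Take $v_0\in H^2(B_1)$ with $\Delta v_0=f_\infty$. Then $v-v_0$ is harmonic in $B_1\setminus\{0\}$ and has zero flux around the origin. Hence its expansion has no logarithmic term. It has no negative powers of $|y|$ either, because $|y|\nabla(v-v_0)\in L^2(B_1)$ while $|y|^{-1}\notin L^2(B_1)$. Thus $v\in H^2_{\loc}(\R^2)$ and $\Delta v=f_\infty$.
\end{proof}

\begin{lem}\label{lem:budget}
We have $\frac12\|\nabla v\|_G^2+\varphi^2\leq1$.
\end{lem}

\begin{proof}
Let $Lv=\Delta v-\frac12y\cdot\nabla v\in L^2_G$, and let $\bar v$ be the Gaussian mean of $v$. The Gaussian Poincar\'e inequality reads $\|v-\bar v\|_G^2\leq2\|\nabla v\|_G^2$. Therefore
\[
\|\nabla v\|_G^2=-\int\ip{v-\bar v,Lv}G\leq\sqrt2\,\|\nabla v\|_G\|Lv\|_G.
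\]
The computation in Lemma \ref{lem:poho} applies to $dv$ in place of $\alpha$. In both places the integrations by parts are justified by a cutoff at radius $R\to\infty$, since $v$ and $(1+|y|)\nabla v$ lie in $L^2_G$. We obtain
\[
\tfrac12\|\nabla v\|_G^2\leq\|Lv\|_G^2=\|\Delta v\|_G^2+\tfrac14\|y^\perp\cdot\nabla v\|_G^2.
\]
By weak lower semicontinuity, $\mu_1\geq|\Delta v|^2G\,dy+\varphi^2\delta_0$. Hence, by \eqref{eq:poho},
\[
\varphi^2+\|\Delta v\|_G^2+\tfrac14\|y^\perp\cdot\nabla v\|_G^2\leq\liminf_{j\to\infty}\Big(\|\hat f_j\|_G^2+\tfrac14\|y^\perp\cdot\hat\alpha_j\|_G^2\Big)=1.\qedhere
\]
\end{proof}

\section{The noncompact part}\label{sec:noncompact}

We now estimate the energy in a disc, which may contain any configuration of bubbles.

\begin{prop}\label{prop:quant}
Given $k$ and $E_0$, there are $\delta_0,C>0$ with the following property. Let $w:\overline B_{4\rho}\to U(k)$ be smooth, with $E(w)\leq E_0$ and
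\[
\delta:=\rho\|f\|_{L^2(B_{4\rho})}+\|\alpha\|_{L^2(B_{4\rho}\setminus B_{\rho/2})}\leq\delta_0.
\]
Then for some $n\in\Z$,
\begin{equation}\label{eq:quant}
|E(w;B_\rho)-8\pi n|\leq\frac12\|f\|_{L^2(B_\rho)}\big\||y|\alpha\big\|_{L^2(B_\rho)}+C\delta^2.
\end{equation}
\end{prop}

\begin{proof}
The statement is invariant under scaling, so let $\rho=1$. Put $\An=\{1\leq|y|\leq2\}$.

\emph{Step 1: passing to the sphere.} Multiplying $w$ on the left by a constant does not change $\alpha$. So by Lemma \ref{lem:epsreg} we may assume that $w=\exp v$ on $\An$, with $\|v\|_{H^2(\An)}\leq C\delta$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ near $\overline B_1$. We replace $w$ by $\exp(\chi v)$ on $\An$ and by the identity matrix outside $B_2$, and keep the notation $w,\alpha,f$. Nothing changes in $B_1$, and now
\begin{equation}\label{eq:small}
\|f\|_{L^2(\R^2)}+\|\alpha\|_{L^2(\An)}\leq C\delta,\qquad|E(w)-E(w;B_1)|\leq C\delta^2.
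\end{equation}
We regard $w$ as a map on $\Sp^2=\R^2\cup\{\infty\}$, equipped with a fixed smooth conformal metric which is Euclidean on $B_2$. Below, $\|\cdot\|_p$ is the norm of $L^p(\Sp^2)$.

\emph{Step 2: a loop of almost flat connections.} For $\theta\in[0,2\pi]$ let
\[
A=b\,\alpha+c*\!\alpha,\qquad b=\frac{1-\cos\theta}{2},\quad c=\frac{\sin\theta}{2},
\]
where $*\alpha=\alpha_1dy^2-\alpha_2dy^1$. Note that $A=0$ for $\theta=0$ and $\theta=2\pi$. We have
\[
d\alpha=-\alpha\wedge\alpha,\qquad *\alpha\wedge*\alpha=\alpha\wedge\alpha,\qquad\alpha\wedge*\alpha+*\alpha\wedge\alpha=0.
\]
Since $b^2+c^2=b$, the curvature of $A$ is
\begin{equation}\label{eq:curv}
F_A=dA+A\wedge A=c\,f\,dy^1\wedge dy^2.
\end{equation}
A dot will denote $\p_\theta$. We have $b\dot c-c\dot b=\frac14(\cos\theta-1)$. Over $[0,2\pi]$, each of $\dot b^2$ and $\dot c^2$ has integral $\frac\pi4$, and $\dot b\dot c$ has integral zero. Hence
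\begin{equation}\label{eq:loop}
\int_0^{2\pi}\!\!\int_{\Sp^2}\ip{A\wedge\dot A}\,d\theta=-\pi E(w),\qquad\int_0^{2\pi}|y\cdot\dot A|^2d\theta=\frac\pi4|y|^2|\alpha|^2.
\end{equation}

By \eqref{eq:small}, \eqref{eq:curv} and Lemma \ref{lem:gauge}, there is a smooth map $h:\Sp^2\times[0,2\pi]\to U(k)$ such that $a=h^{-1}Ah+h^{-1}dh$ and $\xi=h^{-1}\dot h$ satisfy
\begin{equation}\label{eq:coulomb}
d^*a=0,\qquad\|a\|_{H^1}\leq C\|F_A\|_2\leq C\delta,\qquad\int_{\An}\xi=0.
\end{equation}
For $\theta=0$ and $\theta=2\pi$ we have $F_A=0$, hence $a=0$, and so $h(\cdot,\theta)$ is constant.

\emph{Step 3: the energy modulo $8\pi$.} We claim that
\begin{equation}\label{eq:CS}
E(w)-\frac2\pi\int_0^{2\pi}\!\!\int_{\Sp^2}\ip{\xi,F_a}\,d\theta\in8\pi\Z.
\end{equation}
View $A$ as a connection $\mathbf A$ on $Y=[0,2\pi]\times\Sp^2$ with no $d\theta$ component. Its gauge transform by $h$ is $\mathbf a=a+\xi\,d\theta$. Let $\mathbf d$ be the exterior derivative on $Y$, and let
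\[
\cs(\mathbf A)=\tr\big(\mathbf A\wedge\mathbf d\mathbf A+\tfrac23\mathbf A\wedge\mathbf A\wedge\mathbf A\big)
\]
be the Chern--Simons form \cite{CS}. Its transformation law is
\[
\cs(\mathbf a)=\cs(\mathbf A)+\mathbf d\tr(\mathbf A\wedge\mathbf dh\,h^{-1})-\tfrac13\tr\big((h^{-1}\mathbf dh)^3\big).
\]
The exact term has integral zero, as $\mathbf A=0$ on $\p Y$. The map $h$ is constant on each component of $\p Y$, so it descends to the suspension $\Sp^3$ of $\Sp^2$. The integral of $\tr((h^{-1}\mathbf dh)^3)$ is then $\pm24\pi^2$ times the class of $h$ in $\pi_3(U(k))$, which is an integer. Thus
\begin{equation}\label{eq:integer}
\int_Y\cs(\mathbf a)-\int_Y\cs(\mathbf A)\in8\pi^2\Z.
\end{equation}
Expanding the two forms, we find $\cs(\mathbf A)=d\theta\wedge\ip{A\wedge\dot A}$ and
\[
\cs(\mathbf a)=d\theta\wedge\tr\big(-a\wedge\dot a+a\wedge d\xi+\xi\,da+2\xi\,a\wedge a\big).
\]
By \eqref{eq:loop} and an integration by parts on $\Sp^2$,
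\[
\int_Y\cs(\mathbf A)=-\pi E(w),\qquad\int_Y\cs(\mathbf a)=\int_0^{2\pi}\!\!\int_{\Sp^2}\big(\ip{a\wedge\dot a}-2\ip{\xi,F_a}\big)d\theta.
\]
Both $a$ and $\dot a$ are coclosed, so $a=*d\psi_1$ and $\dot a=*d\psi_2$ for some $\uu$-valued functions $\psi_1,\psi_2$. Hence $\ip{a\wedge\dot a}=\ip{d\psi_1\wedge d\psi_2}$ is exact and has integral zero. Now \eqref{eq:integer} gives \eqref{eq:CS}.

\emph{Step 4: estimates for $\xi$.} Differentiating $a$ and $F_a=h^{-1}F_Ah$ in $\theta$, we get
\begin{align}
d\xi+[a,\xi]&=\dot a-h^{-1}\dot Ah,\label{eq:dxi}\\
d\dot a+a\wedge\dot a+\dot a\wedge a&=h^{-1}\dot F_Ah+[F_a,\xi].\label{eq:dadot}
\end{align}
We have $d^*\dot a=0$, and $\Sp^2$ carries no nonzero harmonic one-form. So the elliptic estimate for $d+d^*$, the embedding $W^{1,4/3}\subset L^4$ and \eqref{eq:dadot} give
\[
\|\dot a\|_4\leq C\|d\dot a\|_{4/3}\leq C\delta\big(\|\dot a\|_4+1+\|\xi\|_4\big).
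\]
From \eqref{eq:dxi} and the normalization of $\xi$,
\[
\|\xi\|_4\leq C\|d\xi\|_2\leq C\big(\|\dot a\|_4+\|\alpha\|_2+\delta\|\xi\|_4\big).
\]
For small $\delta_0$ these two inequalities imply $\|\xi\|_4\leq C$ and $\|\dot a\|_4\leq C\delta$, with $C$ depending on $k$ and $E_0$.

Now \eqref{eq:dxi}, \eqref{eq:small} and \eqref{eq:coulomb} give $\|d\xi\|_{L^2(\An)}\leq C\delta$. Since $\xi$ has mean zero on $\An$, the Poincar\'e and trace inequalities yield
\begin{equation}\label{eq:xiout}
\|\xi\|_{L^2(\An)}+\|\xi\|_{L^2(\p B_1)}\leq C\delta.
\end{equation}
In $B_1$ we apply the divergence theorem to $|\xi|^2y$, as in the proof of Hardy's inequality. Using \eqref{eq:dxi} and $\ip{\xi,[a,\xi]}=0$,
\[
\int_{B_1}|\xi|^2=\frac12\int_{\p B_1}|\xi|^2-\int_{B_1}\big\langle\xi,\,y\cdot(\dot a-h^{-1}\dot Ah)\big\rangle.
\]
It follows that
\begin{equation}\label{eq:xiin}
\|\xi\|_{L^2(B_1)}\leq\|y\cdot\dot A\|_{L^2(B_1)}+C\delta.
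\end{equation}

\emph{Step 5: conclusion.} We have $|F_a|=|c||f|$, and $f$ vanishes outside $B_2$. By \eqref{eq:CS}, \eqref{eq:xiout} and \eqref{eq:xiin}, there is $n\in\Z$ with
\[
|E(w)-8\pi n|\leq\frac2\pi\|f\|_{L^2(B_1)}\int_0^{2\pi}|c|\,\|y\cdot\dot A\|_{L^2(B_1)}\,d\theta+C\delta^2.
\]
Since $\int_0^{2\pi}c^2\,d\theta=\frac\pi4$, the Cauchy--Schwarz inequality and \eqref{eq:loop} bound the last integral by $\frac\pi4\||y|\alpha\|_{L^2(B_1)}$. Together with \eqref{eq:small}, this proves \eqref{eq:quant}.
\end{proof}

We can now combine the two parts.

\begin{proof}[Proof of Proposition \ref{prop:key}]
For every $\rho\in(0,1]$,
\begin{equation}\label{eq:split}
\Theta(w)=E(w;B_\rho)-\frac12\int_{B_\rho}(1-G)|\alpha|^2+\frac12\int_{|y|>\rho}|\alpha|^2G.
\end{equation}
Take first $\rho=1$. By \eqref{eq:poho}, the last two terms are $O(\eps(w)^2)$. If $\eps(w)$ is small, Proposition \ref{prop:quant} applies with $E_0=e^4\Theta_0$ and $\delta\leq C\eps(w)$. Hence there is an integer $n(w)$ with
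\begin{equation}\label{eq:twosided}
|\Theta(w)-8\pi n(w)|\leq C\eps(w)^2.
\end{equation}

Only the constant in the upper bound remains. Suppose that it fails for some $\sigma>0$. Then there are admissible maps $w_j$ with $\Theta(w_j)\leq\Theta_0$, $0<\eps_j\to0$ and
\begin{equation}\label{eq:contra}
\Theta(w_j)-8\pi n_j>(1+\sigma)\eps_j^2,\qquad n_j=n(w_j).
\end{equation}
Pass to the subsequence of Section \ref{sec:compact}, and fix $\rho\in(0,1)$. We estimate the three terms of \eqref{eq:split}.

By \eqref{eq:poho} and Lemma \ref{lem:limit}, the quantity $\delta_j$ of Proposition \ref{prop:quant} satisfies
\[
\limsup_{j\to\infty}\delta_j/\eps_j\leq C\rho+\|\nabla v\|_{L^2(B_{4\rho})}.
\]
So that proposition applies for large $j$. The integer it produces is $n_j$, since $\Theta(w_j)-E(w_j;B_\rho)\to0$. Therefore
\begin{align*}
\limsup_{j\to\infty}\frac{E(w_j;B_\rho)-8\pi n_j}{\eps_j^2}
&\leq\frac{e^{\rho^2/4}}{2}\,\mu_1(\overline B_\rho)^{1/2}\mu_2(\overline B_\rho)^{1/2}\\
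&\quad+C\big(\rho+\|\nabla v\|_{L^2(B_{4\rho})}\big)^2,
\end{align*}
with $C$ independent of $\rho$. By \eqref{eq:defect}, and because $v\in H^1_{\loc}(\R^2)$, the right-hand side tends to $\frac12\varphi m$ as $\rho\to0$.

The second term has the favorable sign. Since $1-G\geq\frac14|y|^2G$,
\[
\liminf_{j\to\infty}\frac12\int_{B_\rho}(1-G)|\hat\alpha_j|^2\geq\frac18\mu_2(B_\rho)\geq\frac{m^2}8.
\]
By Lemma \ref{lem:limit}(1), the third term divided by $\eps_j^2$ has a limit, which is at most $\frac12\|\nabla v\|_G^2$.

We add these estimates and let $\rho\to0$. Using Lemma \ref{lem:budget},
\begin{align*}
\limsup_{j\to\infty}\frac{\Theta(w_j)-8\pi n_j}{\eps_j^2}
&\leq\frac12\|\nabla v\|_G^2+\frac{\varphi m}{2}-\frac{m^2}8\\
&\leq\frac12\|\nabla v\|_G^2+\frac{\varphi^2}{2}\leq1.
\end{align*}
This contradicts \eqref{eq:contra}.
\end{proof}

\appendix
\renewcommand{\thethm}{\Alph{section}.\arabic{thm}}
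\section{Two elliptic lemmas}

Both statements below are standard. We prove them in the form used above.

\begin{lem}\label{lem:epsreg}
Let $K$ be a closed annulus contained in a bounded open annulus $O\subset\R^2$, and let $y_0\in K$. There are $\delta_1,C>0$, depending on $k,K,O$, with the following property. If $w:O\to U(k)$ is smooth and
\[
\delta:=\|\alpha\|_{L^2(O)}+\|f\|_{L^2(O)}\leq\delta_1,
\]
then $w=w(y_0)\exp v$ on $K$, where $v$ is smooth and
\[
\|v\|_{H^2(K)}\leq C\delta,\qquad\|\alpha-dv\|_{L^2(K)}\leq C\delta^2.
\]
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(O)$ equal $1$ on $K$. By \eqref{eq:divcurl},
\[
\|\nabla(\chi\alpha)\|_{L^2}\leq C\delta+C\big\|\chi|\alpha|^2\big\|_{L^2}.
\]
The embedding $W^{1,1}(\R^2)\subset L^2(\R^2)$ bounds the last norm by $C\delta(\|\nabla(\chi\alpha)\|_{L^2}+\delta)$. For small $\delta_1$ we conclude that $\|\alpha\|_{H^1(K)}\leq C\delta$. Since $dw=w\alpha$, the function $w(y_0)^{-1}w-I$ is $O(\delta)$ in $H^2(K)$, and hence uniformly. We take $v=\log(w(y_0)^{-1}w)$ and note that $|\alpha-dv|\leq C|v||dv|$.
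\end{proof}

The second lemma is Uhlenbeck's gauge theorem \cite{Uhlenbeck82} along a path of connections; compare \cite[Section 2.3]{DK}.

\begin{lem}\label{lem:gauge}
Fix a smooth metric on $\Sp^2$ and an annulus $\An\subset\Sp^2$. There are $\delta_2,C>0$ with the following property. Let $A=A(\theta)$, $\theta\in[0,2\pi]$, be a smooth family of $\uu$-valued one-forms with $A(0)=0$ and $\|F_A\|_2\leq\delta_2$ for all $\theta$. Then there is a smooth map $h:\Sp^2\times[0,2\pi]\to U(k)$ such that $a=h^{-1}Ah+h^{-1}dh$ and $\xi=h^{-1}\dot h$ satisfy, for every $\theta$,
\[
d^*a=0,\qquad\|a\|_{H^1}\leq C\|F_A\|_2,\qquad\int_{\An}\xi=0.
\]
\end{lem}

\begin{proof}
Fix an integer $l\geq3$. For a small constant $\eta>0$, let $\mathcal O$ be the open set of pairs $(\theta,h)\in[0,2\pi]\times H^l(\Sp^2;U(k))$ for which $\|a\|_4<\eta$. On $\mathcal O$, the bilinear form
\[
(\xi,\zeta)\mapsto\int\ip{d\xi+[a,\xi],d\zeta}
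\]
is coercive on the $H^1$ functions with mean zero on $\An$. By the Lax--Milgram theorem and elliptic regularity, the problem
\[
d^*\big(d\xi+[a,\xi]+h^{-1}\dot Ah\big)=0,\qquad\int_{\An}\xi=0
\]
has a unique solution $\xi(\theta,h)\in H^l$, which depends smoothly on $(\theta,h)$.

We solve the ordinary differential equation $\dot h=h\,\xi(\theta,h)$ with $h(0)=I$. Along the solution, $\dot a=d\xi+[a,\xi]+h^{-1}\dot Ah$ is coclosed, so $d^*a=0$. As there are no nonzero harmonic one-forms,
\[
\|a\|_{H^1}\leq C\|da\|_2\leq C\|F_A\|_2+C\|a\|_4^2\leq C\|F_A\|_2+C\eta\|a\|_{H^1}.
\]
For small $\eta$ this gives the asserted bound. If $\delta_2$ is small, it also gives $\|a\|_4\leq\eta/2$.

Starting from this bound, we bootstrap in the system
\[
dh=ha-Ah,\qquad da=h^{-1}F_Ah-a\wedge a,\qquad d^*a=0.
\]
This bounds $h$ in every Sobolev norm, uniformly on the interval of existence, with constants that may depend on the family $A$. So the solution stays in a compact subset of $\mathcal O$ and exists on all of $[0,2\pi]$. By uniqueness it does not depend on $l$, and hence it is smooth.
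\end{proof}

\end{document}
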